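\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Pc}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Mean field games with transport noise]{Well-posedness and restoration of uniqueness for mean field games with arbitrarily weak transport noise}
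\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study mean field games on the torus of dimension $d\le3$ in which all players are advected by one Gaussian velocity field, white in time and rough in space. For a smooth Lipschitz Hamiltonian and smooth nonlocal couplings, with no monotonicity assumption, we prove that the game has exactly one equilibrium, for every horizon and every positive noise intensity. The equilibrium is adapted to the noise, and the value function is Lipschitz in the distribution of the players. First order games are included: the parabolic regularity that we need comes from the Stratonovich-It\^o corrector.
\end{abstract}
\maketitle

MSC Subject Classifications: 49N80, 35Q89, 60H15, 60H50\\

Keywords: mean field games, common noise, transport noise, restoration of uniqueness, backward stochastic partial differential equations

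\section{Introduction}

\subsection{The mean field game system}
Mean field games \cite{LL,HMC} describe Nash equilibria in a continuum of players, each of whom reacts to the distribution of all the others. An equilibrium consists of a value function $u$ and a flow of probability measures $m$ that solve
\begin{equation}\label{e.det}
\begin{aligned}
-\partial_tu-\nu\Delta u+H(x,\nabla u)&=F(x,m), & u(T)&=G(x,m(T)),\\
\partial_tm-\nu\Delta m-\dv(mD_pH(x,\nabla u))&=0, & m(0)&=m_0 .
\end{aligned}
\end{equation}
Here $\nu\ge0$ is the strength of the idiosyncratic noise, and the game is of first order if $\nu=0$. Solutions exist under mild assumptions. Uniqueness is known for short horizons or under a monotonicity condition. It fails in general, even for smooth data and $\nu>0$ \cite{BF,BC}. The standard theory of games with a common noise also relies on monotonicity for uniqueness \cite{CDL,CDLL,CS}.

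It is a well-known question whether a common noise can take the place of monotonicity, in the way that noise restores uniqueness for ordinary differential equations. The answer is positive when the state of the population is finite dimensional. This was shown for linear-quadratic games by Foguen Tchuendom \cite{FT}, and for finite state games by Bayraktar, Cecchin, Cohen and Delarue \cite{BCCD}.

For general couplings on a continuous state space, the closest results are those of Delarue \cite{D} and of Delarue and Hammersley \cite{DH}. In \cite{D} the players carry labels on a circle and are forced by an Ornstein-Uhlenbeck process in the label variable, which adds a local interaction between labels to the game. In \cite{DH} a reflected version of this process gives a noise that is intrinsic to the space of measures. That construction uses quantile functions and is limited to $d=1$. To our knowledge, the question has remained open for an intrinsic noise when $d\ge2$, and in every dimension for a common noise of the usual form $\sigma(X_t)\,dW_t$.

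\subsection{Games with transport noise and restoration of uniqueness}
We answer it for $d\le3$. A player who uses the control $a$ moves according to
\begin{equation}\label{e.player}
dX_t=a_t\,dt+\sqrt{2\nu}\,dB_t+\eps\sum_j\sigma_j(X_t)\,dW^j_t .
\end{equation}
The Brownian motion $B$ is private. The field $\sum_j\sigma_jW^j$ is common to all players and is a compressible Kraichnan field of small H\"older exponent $\alpha$. The population then solves a Fokker-Planck equation with the transport noise $-\eps\sum_j\dv(\sigma_jm)\circ dW^j$. We prove that, for every $\eps>0$, $\nu\ge0$ and $T>0$, there is exactly one equilibrium.

Our starting point is the work of Lin, Liu and Wang \cite{LLW} on the Nernst-Planck-Navier-Stokes system, which builds on \cite{Gal,FL,Luo}. There the Stratonovich-It\^o corrector of a transport noise acts as a true diffusion on the densities, because the martingale term is weak in negative Sobolev norms. We apply this mechanism in dual form, to the Hamilton-Jacobi equation. With a common noise that equation contains the terms
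\[
\kappa\Delta u+\eps\sum_j\sigma_j\cdot\nabla v_j ,
\]
where $\kappa\Delta$ is the corrector and the $v_j$ are the martingale integrands of $u$. For constant $\sigma_j$ the second term cancels the smoothing of the first. For a noise with enough energy in high modes it does not. We need the effect at all frequencies, so we replace the single shell of modes in \cite{LLW} by a power law. Estimates of this type for the forward equation are due to Coghi and Maurelli \cite{CM} and to Galeati, Grotto and Maurelli \cite{GGM}; see \cite{LT} for the torus.

The regularity gained from the corrector places the optimal feedback in the Cameron-Martin space of the noise, even when $\nu=0$. A Girsanov transformation then removes the feedback from the forward equation. The system decouples, and we are left with a quadratic backward equation, which we solve globally. Absorbing a drift into the noise is a known device: see \cite{FT} for games, \cite{Marx} for McKean-Vlasov equations, and the account in \cite{LT} of Flandoli's proposal for the Euler equations. Our fixed point norms follow Tevzadze \cite{Tev}, and the passage from a Lipschitz decoupling field to uniqueness follows the finite dimensional theory \cite{D02}.

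We do not treat $d\ge4$, Hamiltonians of superlinear growth, or the limit $\eps\to0$.

\subsection{Organization of the paper}
Section \ref{s.prelim} fixes the setting and states Theorems \ref{t.wp} and \ref{t.game}. The decoupled system is solved in Section \ref{s.dec}. Section \ref{s.wp} returns to the coupled system, and Section \ref{s.game} identifies its solution with the equilibrium of the game. The deterministic estimates are proved in the Appendix.

\section{Preliminaries and main results}\label{s.prelim}

\subsection{Preliminaries}
Let $1\le d\le3$ and let $\T^d=\R^d/2\pi\Z^d$ carry the normalized Lebesgue measure. Let $\Pc$ be the compact set of probability measures on $\T^d$. We write $\jb k=(1+|k|^2)^{1/2}$, $\Lambda=(1-\Delta)^{1/2}$, and $\|f\|_l^2=\sum_k\jb k^{2l}|\hat f(k)|^2$ for the norm of $H^l$. The $L^2$ pairing is $\langle\cdot,\cdot\rangle$, the inner product of $H^l$ is $\langle\cdot,\cdot\rangle_l$, and $P_n$ is the projection on the modes $|k|\le n$. For a sequence $v=(v_j)$ we put $\|v\|_l^2=\sum_j\|v_j\|_l^2$ and denote the resulting space by $\mathbf H^l$.

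Fix $0<\alpha\le\frac1{40}$ and set
\begin{gather*}
\gamma=1-\alpha,\qquad\theta=\frac\alpha\gamma\le\frac1{39},\qquad q=\frac2{2-\theta},\\
r=\frac d2+\alpha,\qquad\beta=\frac d2+\frac23,\qquad s=\frac d2+1-5\alpha,\qquad s'=s-\alpha .
\end{gather*}
Then $\max\{1,r\}<\beta-\alpha$, $\beta<s'$, $s+\gamma=s'+1$ and $r+1=s+6\alpha=s'+7\alpha$. We often use
\begin{equation}\label{e.interp}
\|u\|_{l+n\alpha}\le\|u\|_l^{1-n\theta}\|u\|_{l+\gamma}^{n\theta},\qquad0\le n\le7 .
\end{equation}

Let $(\sigma_j)$ be the real trigonometric orthonormal basis of $H^r(\T^d;\R^d)$. A stochastic basis is a filtered probability space $(\Omega,\Fc,(\Fc_t),\Pb)$ satisfying the usual conditions, together with independent $(\Fc_t)$-Brownian motions $W=(W^j)$. We write $\E_t=\E[\,\cdot\,|\Fc_t]$. The field $\sum_j\sigma_jW^j$ has spatial covariance $\sum_k\jb k^{-d-2\alpha}e^{ik\cdot(x-y)}\,\mathrm{Id}$. The corrector of the transport noise is $\kappa\Delta$, where
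\[
\kappa=\frac{\eps^2}2\sum_{k\in\Z^d}\jb k^{-2r}.
\]

We make two assumptions on the data.
\begin{itemize}
\item[(H)] $H\in C^4(\T^d\times\R^d)$, and $D_pH$ and its derivatives up to order three are bounded.
\item[(C)] $F,G:\Pc\to H^3$ satisfy $\|F(\mu)-F(\mu')\|_3+\|G(\mu)-G(\mu')\|_3\le C\|\mu-\mu'\|_{-3}$.
\end{itemize}
Globally Lipschitz Hamiltonians are also the setting of \cite{CDLL}. Assumption (C) holds for $f(x,(K*\mu)(x))$ with any smooth $f$ and $K$, and for smooth functions of $x$ and of finitely many smooth moments of $\mu$. Constants $C,c>0$, and those implied by $\lesssim$, may depend on $d,\alpha,\eps,T,H,F,G$. They never depend on $\nu$, $m_0$ or the stochastic basis.

Put
\[
b(u)=-D_pH(\cdot,\nabla u),\qquad\A(u,v)=(\nu+\kappa)\Delta u+\eps\sum_j\sigma_j\cdot\nabla v_j .
\]
By \eqref{e.cross} below, $\A$ maps $H^2\times\mathbf H^1$ into $L^2$. The mean field game system associated with \eqref{e.player} is, in It\^o form,
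\begin{align}
dm&=\big[(\nu+\kappa)\Delta m-\dv(m\,b(u))\big]dt-\eps\sum_j\dv(\sigma_jm)\,dW^j, & m_{t=0}&=m_0,\label{e.FP}\\
du&=-\big[\A(u,v)-H(\cdot,\nabla u)+F(m)\big]dt+dN, & u_T&=G(m_T),\label{e.HJ}
\end{align}
where $N$ is a martingale with $d[N,W^j]=v_j\,dt$. We allow $N$ to have a part orthogonal to $W$. In this way equilibria that use additional common randomness, like the weak equilibria of \cite{CDL}, are not excluded in advance.

\begin{definition}[Solution]\label{d.sol}
\begin{enumerate}[(i)]
\item An \emph{admissible flow} is a continuous adapted $\Pc$-valued process $m$ with $\int\|m_t\|_{1-\beta}^2\,dt<\infty$ a.s. Forward equations are tested against the functions $e^{ik\cdot x}$.
\item Let $I=[t_0,t_1]$, and let $f$ be progressively measurable with $\int_I\|f\|_0\,dt\in L^2(\Omega)$. A \emph{solution} of
\begin{equation}\label{e.lin}
du=-[\A(u,v)+f]\,dt+dN,\qquad u_{t_1}=g,
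\end{equation}
is a progressively measurable pair $(u,v)\in L^2(\Omega\times I;H^2\times\mathbf H^1)$ with $u_{t_1}=g$ such that, for each $k$,
\[
N_t(k)=\hat u_t(k)+\int_{t_0}^t(\A(u,v)+f)^\wedge(k)\,d\tau
\]
is a c\`adl\`ag square integrable martingale with $d[N(k),W^j]=\hat v_j(k)\,dt$.
\item A solution of \eqref{e.FP}--\eqref{e.HJ} is a triple $(m,u,v)$ such that $m$ is an admissible flow satisfying \eqref{e.FP} and $(u,v)$ is a solution of \eqref{e.HJ}.
\end{enumerate}
\end{definition}

Lemma \ref{l.apriori} shows that \eqref{e.HJ} alone forces $u_t\in C^1$ for almost every $(t,\omega)$, so the product $m\,b(u)$ is well defined.

\begin{remark}
The integrability condition in (i) has a natural meaning. When $\nu=0$, equation \eqref{e.player} has rough coefficients and need not have strong solutions \cite{LR}. The Dirac mass carried by a single weak solution satisfies the forward equation, but it describes one player and not the population. Condition (i) rules it out. The condition holds for the limit of the conditional laws of smooth approximations, whatever $m_0$ is (Proposition \ref{p.forward}).
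\end{remark}

\subsection{Main results}
The first theorem concerns the system.

\begin{theorem}[Global well-posedness]\label{t.wp}
Assume (H) and (C). Let $\eps>0$, $\nu\ge0$, $T>0$ and $m_0\in\Pc$. On every stochastic basis, \eqref{e.FP}--\eqref{e.HJ} has exactly one solution. It is adapted to the completed filtration of $W$. Moreover, there is a deterministic map $U:[0,T]\times\Pc\to H^s$, independent of $m_0$, such that $u_t=U(t,m_t)$ a.s.\ for every $t$, and
\begin{equation}\label{e.U}
\|U(t,\mu)\|_s\le C,\qquad\|U(t,\mu)-U(t,\mu')\|_{s'}\le C\|\mu-\mu'\|_{-\beta}.
\end{equation}
The constant $C$ is independent of $\nu$.
\end{theorem}

The second theorem concerns the game. Suppose that
\begin{equation}\label{e.Leg}
H(x,p)=\max_{a\in A}\{-a\cdot p-L(x,a)\},
\end{equation}
with $A\subset\R^d$ compact and $L$ continuous. A \emph{strategy} is a pair $(a,\rho)$. Here $a=a(t,\omega,x)$ is an $A$-valued feedback, measurable for the product of the progressive and Borel $\sigma$-fields, and $\rho$ is an admissible flow that starts at $m_0$ and solves \eqref{e.FP} with $a$ in place of $b(u)$. Its cost against a flow $m$ is
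\[
J(a,\rho;m)=\E\Big[\int_0^T\langle L(\cdot,a_t)+F(m_t),\rho_t\rangle\,dt+\langle G(m_T),\rho_T\rangle\Big].
\]
An \emph{equilibrium} is a strategy $(a,m)$ that minimizes $J(\,\cdot\,;m)$ among all strategies.

\begin{theorem}[Restoration of uniqueness]\label{t.game}
Assume \eqref{e.Leg} and the hypotheses of Theorem \ref{t.wp}. On every stochastic basis the game has an equilibrium $(a,m)$. The flow $m$ is unique and is the one in Theorem \ref{t.wp}, and $a=b(u)$ almost everywhere for $m_t(dx)\,dt\,d\Pb$.
\end{theorem}

\begin{remark}
Uniqueness fails for $\eps=0$ within this class of data. Take $d=1$, $\nu=0$, $m_0=\delta_0$, $H=\sqrt{1+p^2}$, $F=0$ and $G(x,\mu)=-K\sin x\int\sin y\,\mu(dy)$, with $T\le1<KT$. Staying at $0$ is an equilibrium. So is moving at constant speed to $y$, or to $-y$, where $y\in(0,T)$ solves $y/\sqrt{T^2-y^2}=K\sin y\cos y$.
\end{remark}

\section{Analysis of the decoupled system}\label{s.dec}

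For $b\in H^r(\T^d;\R^d)$ put $b^j=\langle b,\sigma_j\rangle_r$ and $v[b]=\sum_jb^jv_j$, so that $\|v[b]\|_l\le\|b\|_r\|v\|_l$. We consider
\begin{equation}\label{e.free}
dm=(\nu+\kappa)\Delta m\,dt-\eps\sum_j\dv(\sigma_jm)\,dW^j
\end{equation}
and, for $\lambda\in\{0,1\}$,
\begin{equation}\tag{$B_\lambda$}
du=-\big[\A(u,v)-H(\cdot,\nabla u)+\varphi+\lambda\eps^{-1}v[b(u)]\big]dt+dN,\qquad u_T=g .
\end{equation}
Throughout, $\varphi$ is progressively measurable, $g$ is $\Fc_T$-measurable, and both are bounded in $H^3$ by $\sup_\mu(\|F(\mu)\|_3+\|G(\mu)\|_3)$. The \emph{decoupled system} consists of \eqref{e.free} for an admissible flow $m$, and of $(B_1)$ with $\varphi=F(m)$ and $g=G(m_T)$.

On an interval $I=[t_0,t_1]$ we use the norms
\begin{gather*}
\|D\|_{\B^a}=\sup_{t\in I}\Big\|\E_t\int_t^{t_1}|D|^a\,d\tau\Big\|_{L^\infty(\Omega)}^{1/a},\qquad|(u,v)|_l=\|u\|_{l+\gamma}+\|v\|_{l-\alpha},\\
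\tn{(u,v)}_l=\|u\|_{L^\infty(\Omega\times I;H^l)}+\big\||(u,v)|_l\big\|_{\B^2}.
\end{gather*}
We write $\|f\|_{\B^a(H^l)}$ for the $\B^a$ norm of $\|f\|_l$. A solution is called \emph{regular} if $\tn{(u,v)}_s<\infty$. The bound on $\|u_t\|_s$ then holds a.s.\ for all $t$, by right continuity of the Fourier coefficients. This section proves the following result.

\begin{theorem}\label{t.dec}
For each $t_0\in[0,T]$ and $\mu\in\Pc$, the decoupled system has a regular solution on $[t_0,T]$ with $m_{t_0}=\mu$. This solution is adapted to the increments of $W$ after $t_0$, and $dN=\sum_jv_j\,dW^j$. There is a deterministic map $U$ satisfying \eqref{e.U} such that every regular solution, on any stochastic basis, satisfies $u_t=U(t,m_t)$ a.s.\ for each $t$.
\end{theorem}
\begin{proof}
Work on the canonical space of the increments after $t_0$, with its completed filtration. Proposition \ref{p.forward} gives $m$, and Proposition \ref{p.exist} gives $(u,v)$. The martingale representation theorem gives $dN=\sum_jv_j\,dW^j$. The value $u_{t_0}$ is deterministic, and we call it $U(t_0,\mu)$. On an arbitrary basis, composing with the increments of $W$ gives a regular solution, since the increments after any time $t$ are independent of $\Fc_t$. Propositions \ref{p.exist} and \ref{p.stab} give \eqref{e.U}.

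Now take any regular solution and fix $t$. Comparing it with the solution started from $\mu$ at time $t$, Proposition \ref{p.stab} gives $\|u_t-U(t,\mu)\|_{s'}\le C\|m_t-\mu\|_{-\beta}$ a.s. This holds simultaneously for $\mu$ in a countable dense subset of $\Pc$. Hence $u_t=U(t,m_t)$.
\end{proof}

\subsection{The forward equation}
Let $\rho$ be the difference of two admissible flows. Suppose that it solves \eqref{e.free} with an additional drift $-\dv\mathcal J$, where $\mathcal J$ is a vector measure with bounded total variation. Put $y=\|\rho\|_{-\beta}^2$. After localization, It\^o's formula in the triple $H^{1-\beta}\subset H^{-\beta}\subset H^{-1-\beta}$ applies \cite[Theorem 4.2.5]{PR}. Lemma \ref{l.corr} and the inequality $\|\dv\mathcal J\|_{-\beta-\gamma}\le\|\mathcal J\|_{-r}$ give
\begin{equation}\label{e.fito}
dy\le\big[-c\|\rho\|_{\gamma-\beta}^2+Cy+2\|\mathcal J\|_{-r}\|\rho\|_{\gamma-\beta}\big]dt+dM .
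\end{equation}
Here $dM=2\eps\sum_j\langle\sigma_j,\rho\nabla\Lambda^{-2\beta}\rho\rangle\,dW^j$. By Lemma \ref{l.bil},
\begin{equation}\label{e.qv}
d[M]=4\eps^2\|\rho\nabla\Lambda^{-2\beta}\rho\|_{-r}^2\,dt\le Cy\|\rho\|_{\gamma-\beta}^2\,dt .
\end{equation}

\begin{proposition}\label{p.forward}
For each $t_0$ and $\mu\in\Pc$, equation \eqref{e.free} has an admissible solution with $m_{t_0}=\mu$, adapted to the increments of $W$ after $t_0$. There is $p>2$ such that any two admissible solutions satisfy
\begin{equation}\label{e.Lp}
\E_t\|m_\tau-m'_\tau\|_{-\beta}^p\le C\|m_t-m'_t\|_{-\beta}^p,\qquad t\le\tau\le T .
\end{equation}
\end{proposition}
\begin{proof}
Take smooth probability densities $\mu^n\to\mu$. Let $m^n$ solve \eqref{e.free} from $\mu^n$, with the sum restricted to the $\sigma_j$ of frequency at most $n$ and with $\nu+\kappa$ unchanged. Let $\kappa_n<\kappa$ be the corrector coefficient of the truncated noise. The equation is strictly parabolic with smooth coefficients, so $m^n$ is smooth. It is the conditional density, given $W$, of a diffusion driven by the truncated noise and by an independent Brownian motion of diffusivity $\nu+\kappa-\kappa_n$ \cite{RL}. In particular $m^n_t\in\Pc$.

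The set $\Pc$ is bounded in $H^{\alpha-\beta}$. It\^o's formula and Lemma \ref{l.corr} with $l=\beta-\alpha$ therefore give $\E\int\|m^n\|_{1-\beta}^2\,dt\le C$. Let $m$ be a weak limit in $L^2(\Omega\times[t_0,T];H^{1-\beta})$. It is progressively measurable, and by convexity it lies in $\Pc$ almost everywhere. The equation for each Fourier coefficient is linear and passes to the limit. Indeed, the omitted $\sigma_j$ satisfy $\sum|\sigma_j(x)|^2\to0$ uniformly in $x$. These equations provide a version with continuous Fourier coefficients. Since $\Pc$ is compact, this version lies in $\Pc$ at all times.

For \eqref{e.Lp}, apply It\^o's formula to $(\delta+y)^{p/2}$, with $\mathcal J=0$. By \eqref{e.qv}, the second order term is at most $Cp(p-2)(\delta+y)^{p/2-1}\|\rho\|_{\gamma-\beta}^2$. If $p-2$ is small, the dissipation in \eqref{e.fito} absorbs it. Thus $e^{-Ct}(\delta+y)^{p/2}$ is a nonnegative local supermartingale. Let $\delta\to0$.
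\end{proof}

\subsection{The linear backward equation}
The next lemma is where the corrector regularizes the value function.

\begin{lemma}\label{l.energy}
Let $1<l\le s$. Let $(u,v)\in L^2(\Omega\times I;H^{l+1}\times\mathbf H^l)$ solve \eqref{e.lin} with $f=f_1+f_2$. Then
\begin{multline}\label{e.energy}
\|u_t\|_l^2+c\,\E_t\int_t^{t_1}|(u,v)|_l^2\,d\tau\le\E_t\|g\|_l^2\\
+\E_t\int_t^{t_1}\big(C\|u\|_l^2+2\|u\|_{l+\gamma}\|f_1\|_{l-\gamma}+2\|u\|_{l+\alpha}\|f_2\|_{l-\alpha}\big)d\tau .
\end{multline}
For $l=1$ the same inequality holds with $c=0$.
\end{lemma}
\begin{proof}
Apply It\^o's formula to $|\hat u(k)|^2$. The conditional quadratic variation of $N(k)$ on $[t,t_1]$ is at least $\E_t\int_t^{t_1}\sum_j|\hat v_j(k)|^2d\tau$. Multiply by $\jb k^{2l}$ and sum over $k$. The terms coming from $\A$ are absolutely summable by \eqref{e.cross}, and the terms coming from $f$ are bounded as in \eqref{e.energy}. It remains to bound $2\langle u,\A(u,v)\rangle_l-\|v\|_l^2$ from above.

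Put $\rho=\Lambda^{2l}u$ and $z_j=v_j+\eps\Lambda^{-2l}\dv(\sigma_j\rho)$. We drop the viscous term, which is nonpositive, and complete the square:
\[
2\langle u,\A(u,v)\rangle_l-\|v\|_l^2\le-\|z\|_l^2+\eps^2\sum_j\|\dv(\sigma_j\rho)\|_{-l}^2-2\kappa\|\nabla\rho\|_{-l}^2 .
\]
By Lemma \ref{l.corr}, the right side is at most $-\|z\|_l^2-c\|u\|_{l+\gamma}^2+C\|u\|_l^2$, with $c=0$ if $l=1$. Finally, \eqref{e.cross} with index $l+\alpha$ gives $\|v\|_{l-\alpha}\le\|z\|_l+C\|u\|_{l+\gamma}$.
\end{proof}

We record three facts about the norms $\B^a$. If $|I|=h$ and $(a_1+a_2)a\le2$, the conditional H\"older inequality gives
\begin{equation}\label{e.holder}
\|D^{a_1}Z^{a_2}\|_{\B^a}\le h^{\frac1a-\frac{a_1+a_2}2}\|D\|_{\B^2}^{a_1}\|Z\|_{\B^2}^{a_2}.
\end{equation}
Successive conditioning gives
\begin{equation}\label{e.mom}
\E_t\Big(\int_t^{t_1}|D|\,d\tau\Big)^n\le n!\,\|D\|_{\B^1}^n .
\end{equation}
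Finally, let $a<2$ and $K>0$. By \eqref{e.holder}, $\|KD^a\|_{\B^1}\le\frac12$ on short intervals. Summing \eqref{e.mom} on each of them gives Khasminskii's bound
\begin{equation}\label{e.exp}
\E_t\exp\Big(K\int_t^{t_1}|D|^a\,d\tau\Big)\le C(K,a,T,\|D\|_{\B^2}).
\end{equation}

\begin{lemma}\label{l.lin}
Let $1+\alpha\le l\le s$. Let $g\in L^2(\Omega;H^l)$ be $\Fc_{t_1}$-measurable, and let $f_1\in L^2(\Omega\times I;H^{l-\gamma})$ and $f_2\in\B^q(H^{l-\alpha})$ be progressively measurable. Then \eqref{e.lin} with $f=f_1+f_2$ has a unique solution, and
\begin{equation}\label{e.linest}
\|u_t\|_l^2+\E_t\int_t^{t_1}|(u,v)|_l^2\,d\tau\le C\E_t\Big[\|g\|_l^2+\int_t^{t_1}\|f_1\|_{l-\gamma}^2\,d\tau\Big]+C\|f_2\|_{\B^q(H^{l-\alpha})}^2 .
\end{equation}
\end{lemma}
\begin{proof}
Uniqueness follows from Lemma \ref{l.energy} with $l=1$ and Gronwall's inequality.

For existence, project the equation by $P_n$, and replace $f_2$ by $f_2\mathbf 1_{\{\|f_2\|_{l-\alpha}\le n\}}$. The result is a finite dimensional backward equation with a Lipschitz driver and square integrable data. It has a unique square integrable solution in any filtration \cite{EH}. The proof of \eqref{e.energy} applies to it unchanged. By linearity we may treat $(g,f_1)$ and $f_2$ separately.

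If $f_2=0$, the inequalities of Young and Gronwall give \eqref{e.linest}. If $g=f_1=0$, the previous case shows that $X=\|u\|_{L^\infty(\Omega\times I;H^l)}$ is finite, because the truncated source is bounded. By \eqref{e.interp},
\[
\|u\|_{l+\alpha}\|f_2\|_{l-\alpha}\le\delta\|u\|_{l+\gamma}^2+C_\delta X^{2-q}\|f_2\|_{l-\alpha}^q .
\]
So the left side of \eqref{e.linest} is at most $CX^{2-q}\|f_2\|_{\B^q(H^{l-\alpha})}^q$. This bounds $X$ and gives \eqref{e.linest}, uniformly in $n$.

Pass to a weak limit $(u,v)$ in $L^2(\Omega\times I;H^{l+\gamma}\times\mathbf H^{l-\alpha})$. The truncated sources converge in $L^2(\Omega;L^1(I;L^2))$, by \eqref{e.mom} and dominated convergence. The identities
\[
\hat u_t(k)=\E_t\Big[\hat g(k)+\int_t^{t_1}(\A(u,v)+f)^\wedge(k)\,d\tau\Big],\qquad\E\Big[N_{t_1}(k)\int_I\phi\,dW^j\Big]=\E\int_I\phi\,\hat v_j(k)\,d\tau,
\]
with $\phi$ bounded and progressively measurable, are linear and pass to the limit. So $(u,v)$ is a solution. Estimate \eqref{e.linest}, tested against events in $\Fc_t$, is preserved by weak lower semicontinuity.
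\end{proof}

\subsection{Uniform estimates and global solutions}
We begin with the Hamilton-Jacobi equation itself.

\begin{lemma}\label{l.apriori}
There is a constant $R_0$ such that every solution of $(B_0)$ on an interval $[t_0,T]$ satisfies $\tn{(u,v)}_s\le R_0$.
\end{lemma}
\begin{proof}
Let $l=\min\{s,2-\alpha\}$. Then $l-\gamma\le1$ and $l<2<l+\gamma$. By (H), the source $f_1=\varphi-H(\cdot,\nabla u)$ satisfies $\|f_1\|_1\lesssim1+\|u\|_2$. So Lemma \ref{l.lin} applies, and by uniqueness
\[
\|u_t\|_l^2+\E_t\int_t^T|(u,v)|_l^2\,d\tau\le C+C\E_t\int_t^T\|u\|_2^2\,d\tau .
\]
Use $\|u\|_2^2\le\delta\|u\|_{l+\gamma}^2+C_\delta\|u\|_l^2$ and Gronwall's inequality to get $\tn{(u,v)}_l\le C$. If $d\le2$, then $l=s$ and we are done.

If $d=3$, then $l=2-\alpha$. Apply \eqref{e.comp1} with index $s-\gamma=\frac32-4\alpha$:
\[
\|H(\cdot,\nabla u)\|_{s-\gamma}\lesssim\big(1+\|u\|_{l+\frac12+2\alpha}\big)\big(1+\|u\|_{l+\frac12-3\alpha}\big)\lesssim1+\|u\|_{l+\gamma}.
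\]
The last step is interpolation. It uses the bound on $\|u\|_l$ and the identity $(\frac12+2\alpha)+(\frac12-3\alpha)=\gamma$. Thus $\|f_1\|_{\B^2(H^{s-\gamma})}\le C$, and Lemma \ref{l.lin} with index $s$ concludes the proof.
\end{proof}

Next we estimate the nonlinear terms. Let $(u,v)$ and $(u',v')$ satisfy $\|u\|_s,\|u'\|_s\le R$. Put $(\bar u,\bar v)=(u-u',v-v')$ and
\[
D=1+|(u,v)|_s+|(u',v')|_s,\qquad Y=\|\bar u\|_{s'},\qquad Z=|(\bar u,\bar v)|_{s'}.
\]
By \eqref{e.interp}, $\|u\|_{r+1}\le C_RD^{6\theta}$, the same holds for $u'$, and $\|\bar u\|_{r+1}\le Y^{1-7\theta}Z^{7\theta}$. Lemma \ref{l.comp} then gives
\begin{gather}
\|b(u)\|_r\le C_RD^{12\theta},\qquad\|H(\cdot,\nabla u)\|_r\le C_RD^{18\theta},\qquad\|v[b(u)]\|_{s-\alpha}\le C_RD^{1+12\theta},\label{e.n1}\\
\|H(\cdot,\nabla u)-H(\cdot,\nabla u')\|_r\le C_RD^{12\theta}Y^{1-7\theta}Z^{7\theta},\label{e.n2}\\
\|v[b(u)]-v'[b(u')]\|_{s'-\alpha}\le C_R\big(D^{12\theta}Z+D^{1+12\theta}Y^{1-7\theta}Z^{7\theta}\big).\label{e.n3}
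\end{gather}
For \eqref{e.n3} we wrote the difference as $\bar v[b(u)]+v'[b(u)-b(u')]$. When there is only one pair, we take $(u',v')=0$.

The first bound in \eqref{e.n1} says that the feedback lies in the Cameron-Martin space $H^r$. This allows us to pass between $(B_0)$ and $(B_1)$.

\begin{lemma}\label{l.gir}
Let $(u,v)$ solve $(B_\lambda)$ on $[t_0,T]$ with $\tn{(u,v)}_s\le R$. Put $b=b(u)$, $\varsigma=(-1)^\lambda\eps^{-1}$, and
\[
W'^j_t=W^j_t+\varsigma\int_{t_0}^{t\vee t_0}b^j\,d\tau,\qquad M_t=-\varsigma\sum_j\int_{t_0}^tb^j\,dW^j,\qquad d\Pb'=e^{M_T-\frac12[M]_T}\,d\Pb .
\]
Then $\Pb'$ is a probability equivalent to $\Pb$, and the $W'^j$ are independent Brownian motions under $\Pb'$. On the new basis, $(u,v)$ is a solution of $(B_{1-\lambda})$ with $\tn{(u,v)}_s\le C_R$.
\end{lemma}
\begin{proof}
We have $d[M]=\eps^{-2}\|b\|_r^2\,dt\le C_RD^{24\theta}dt$ and $24\theta<2$. So \eqref{e.exp} gives Novikov's condition. Let $\mathcal E=e^{M-[M]/2}$. By the Cauchy-Schwarz inequality and \eqref{e.exp},
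\[
\E_t(\mathcal E_T/\mathcal E_t)^2\le\big(\E_te^{6([M]_T-[M]_t)}\big)^{1/2}\le C_R .
\]
Together with \eqref{e.mom}, this gives $\E'_t\int_t^TD^2\,d\tau\le C_R$, which is the claimed bound.

By Girsanov's theorem, $N'=N+\varsigma\int v[b]\,d\tau$ is a local martingale under $\Pb'$, and $d[N',W'^j]=v_j\,dt$. Substituting $N'$ for $N$ turns $(B_\lambda)$ into $(B_{1-\lambda})$. The equation shows that $\sup_t|N'_t(k)|$ is bounded by a constant multiple of $1+\int D^2d\tau$. By \eqref{e.mom}, $N'(k)$ is a square integrable martingale.
\end{proof}

\begin{proposition}\label{p.exist}
For $\lambda\in\{0,1\}$ and any $t_0$, equation $(B_\lambda)$ has a regular solution on $[t_0,T]$. There is a constant $R_1$ such that every regular solution satisfies $\tn{(u,v)}_s\le R_1$.
\end{proposition}
\begin{proof}
For $\lambda=0$ the bound is Lemma \ref{l.apriori}. For $\lambda=1$, pass to $(B_0)$ by Lemma \ref{l.gir}, apply Lemma \ref{l.apriori}, and use Lemma \ref{l.gir} again to return to the original measure. We enlarge $R_1$ so that also $\|g\|_s\le R_1$.

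It now suffices to solve the equation on $I=[t_1-h,t_1]$, for any terminal value bounded by $R_1$ in $H^s$, with $h$ depending only on $R_1$ and the data. The uniform bound then lets us continue backward in finitely many steps.

Let $\mathcal K$ be the set of progressively measurable pairs on $I$ with $\tn{(u,v)}_s\le R$. By Fatou's lemma it is complete for the metric $\tn{\cdot}_{s'}$. For $(u,v)\in\mathcal K$, let $\Gamma(u,v)$ be the solution of \eqref{e.lin} with
\[
f_1=\varphi-H(\cdot,\nabla u),\qquad f_2=\lambda\eps^{-1}v[b(u)] .
\]
Note that $s-\gamma<r$, $19\theta<1$ and $(1+19\theta)q<2$. By \eqref{e.linest} with $l=s$, \eqref{e.n1} and \eqref{e.holder},
\[
\tn{\Gamma(u,v)}_s\le C(1+R_1)+C_Rh^c .
\]
By \eqref{e.linest} with $l=s'$, \eqref{e.n2}, \eqref{e.n3} and \eqref{e.holder},
\[
\tn{\Gamma(u,v)-\Gamma(u',v')}_{s'}\le C_Rh^c\,\tn{(\bar u,\bar v)}_{s'}.
\]
Take $R=C(1+R_1)+1$ and then $h$ small. The map $\Gamma$ is a contraction of $\mathcal K$, and its fixed point is the required solution.
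\end{proof}

\subsection{Stability of the decoupled system}

\begin{proposition}\label{p.stab}
Two regular solutions of the decoupled system on the same stochastic basis satisfy
\[
\|u_t-u'_t\|_{s'}\le C\|m_t-m'_t\|_{-\beta}\quad\text{a.s., for each }t .
\]
\end{proposition}
\begin{proof}
Define $D,Y,Z$ as above, with $R=R_1$. Since $s+\gamma=s'+1$ and $s-\alpha=s'$, Lemma \ref{l.energy} applies to $(\bar u,\bar v)$ with $l=s'$. Take for $f_1$ the difference of the terms $F-H$, and for $f_2$ the difference of the terms $\eps^{-1}v[b]$. Let $w=\|m-m'\|_{-\beta}$. By (C), \eqref{e.interp}, \eqref{e.n2} and \eqref{e.n3}, the source terms in \eqref{e.energy} are bounded by a constant times
\[
Zw+D^{12\theta}Y^{1-7\theta}Z^{1+7\theta}+D^{12\theta}Y^{1-\theta}Z^{1+\theta}+D^{1+12\theta}Y^{2-8\theta}Z^{8\theta}.
\]
By Young's inequality this is at most $\delta Z^2+C_\delta(w^2+D^{3/2}Y^2)$, because
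\[
\frac{24\theta}{1-7\theta}\le\frac34,\qquad\frac{1+12\theta}{1-4\theta}\le\frac{51}{35}<\frac32 .
\]
Put $A_t=C\int_{t_0}^tD^{3/2}d\tau$. We obtain
\[
Y_t^2\le V_t:=\E_t\Big[Cw_T^2+C\int_t^Tw^2\,d\tau+\int_t^TY^2\,dA\Big].
\]
The process $V$ is bounded. Since $Y^2\le V$, the process $e^{A_t}V_t+C\int_{t_0}^te^Aw^2d\tau$ is a local submartingale. By \eqref{e.exp} it is dominated by an integrable variable. Hence
\[
Y_t^2\le C\,\E_t\Big[e^{A_T-A_t}\Big(w_T^2+\int_t^Tw^2\,d\tau\Big)\Big].
\]
Apply H\"older's inequality with exponent $p/2>1$, and then \eqref{e.exp} and \eqref{e.Lp}. The right side is at most $Cw_t^2$.
\end{proof}

\section{Pathwise uniqueness and global well-posedness}\label{s.wp}

Let $b$ be an $H^r$-valued process with $\int\|b\|_r^2\,dt<\infty$, and put $W'^j=W^j+\eps^{-1}\int b^j\,d\tau$. The series $\sum_jb^j\sigma_j$ converges to $b$ in $H^r$, and hence uniformly. So for any admissible flow $m$,
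\begin{equation}\label{e.absorb}
\dv(m\,b)\,dt+\eps\sum_j\dv(\sigma_jm)\,dW^j=\eps\sum_j\dv(\sigma_jm)\,dW'^j .
\end{equation}

\begin{lemma}\label{l.rep}
Every solution of \eqref{e.FP}--\eqref{e.HJ} is regular and satisfies $u_t=U(t,m_t)$ a.s.\ for each $t$.
\end{lemma}
\begin{proof}
Regularity is Lemma \ref{l.apriori}. Apply Lemma \ref{l.gir} with $\lambda=0$. By \eqref{e.absorb}, $(m,u,v)$ is a regular solution of the decoupled system on the new basis. Theorem \ref{t.dec} gives the claim under $\Pb'$, which is equivalent to $\Pb$.
\end{proof}

\begin{proposition}\label{p.unique}
Two solutions of \eqref{e.FP}--\eqref{e.HJ} on the same stochastic basis coincide.
\end{proposition}
\begin{proof}
Let $\rho=m-m'$ and $y=\|\rho\|_{-\beta}^2$. Inequality \eqref{e.fito} holds with
\[
\mathcal J=b(u)\rho+(b(u)-b(u'))m' .
\]
Since $H^r$ is an algebra and $-r\le-\beta+\frac23\gamma$, we have
\[
\|b(u)\rho\|_{-r}\lesssim\|b(u)\|_r\|\rho\|_{-r}\le\|b(u)\|_r\,y^{1/6}\|\rho\|_{\gamma-\beta}^{2/3}.
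\]

The operator $\Lambda^{1-\beta}$ has a nonnegative kernel, so $|f|\le\Lambda^{1-\beta}|\Lambda^{\beta-1}f|$. For continuous $f$ this gives $\int|f|\,dm'\le\|f\|_{\beta-1}\|m'\|_{1-\beta}$, first for mollifications of $m'$ and then in the limit. Finite measures embed in $H^{-r}$, and $D_pH$ is Lipschitz. Therefore
\[
\|(b(u)-b(u'))m'\|_{-r}\lesssim\int|\nabla(u-u')|\,dm'\lesssim\|u-u'\|_\beta\|m'\|_{1-\beta}\lesssim y^{1/2}\|m'\|_{1-\beta}.
\]
The last step uses Lemma \ref{l.rep}, \eqref{e.U} and $\beta<s'$.

Young's inequality now gives
\[
dy\le C\big(1+\|b(u)\|_r^6+\|m'\|_{1-\beta}^2\big)y\,dt+dM .
\]
By \eqref{e.n1}, $\|b(u)\|_r^6\lesssim D^{72\theta}\le D^2$. So the coefficient of $y$ is a.s.\ integrable in time. After multiplication by the integrating factor, $y$ is a nonnegative local supermartingale that starts at zero. Hence $m=m'$. Lemma \ref{l.rep} gives $u=u'$, and taking covariations with $W^j$ gives $v=v'$.
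\end{proof}

\begin{proof}[Proof of Theorem \ref{t.wp}]
Take the solution of the decoupled system given by Theorem \ref{t.dec}, with $t_0=0$ and $\mu=m_0$. Apply Lemma \ref{l.gir} with $\lambda=1$. By \eqref{e.absorb}, we obtain a solution of \eqref{e.FP}--\eqref{e.HJ} on some stochastic basis, and it satisfies $dN=\sum_jv_j\,dW^j$.

With this form of $N$, the system is a countable family of It\^o integral identities, together with initial, terminal and integrability conditions. These remain valid in any larger filtration in which the $W^j$ are independent Brownian motions. So the Yamada-Watanabe argument applies (see \cite{Kurtz}). Take two copies of $(m,u,\int_0^\cdot v\,d\tau)$ that are conditionally independent given $W$. Both solve the system in their joint filtration, and they coincide by Proposition \ref{p.unique}. The solution is therefore an adapted functional of $W$.

This functional defines a solution on every stochastic basis. Uniqueness is Proposition \ref{p.unique}. The remaining statements follow from Lemma \ref{l.rep} and Theorem \ref{t.dec}.
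\end{proof}

\section{Restoration of uniqueness}\label{s.game}

We compare the cost of an arbitrary strategy with the value function.

\begin{lemma}\label{l.verif}
Let $m$ be an admissible flow, and let $(u,v)$ be a regular solution of \eqref{e.HJ} for this flow. Then every strategy satisfies
\begin{equation}\label{e.verif}
J(a,\rho;m)-\E\langle u_0,m_0\rangle=\E\int_0^T\big\langle L(\cdot,a)+a\cdot\nabla u+H(\cdot,\nabla u),\rho\big\rangle\,dt .
\end{equation}
\end{lemma}
\begin{proof}
Apply It\^o's product rule to $\langle P_nu,\rho\rangle$. The Laplacians cancel, and the drift is
\[
\big\langle P_n(H(\cdot,\nabla u)-F(m))+a\cdot\nabla P_nu,\rho\big\rangle+\eps\Big\langle\sum_j\sigma_j\cdot\nabla P_nv_j-P_n\sum_j\sigma_j\cdot\nabla v_j,\rho\Big\rangle .
\]
By \eqref{e.cross} with $l=\beta$, the last term is bounded by $C\|v\|_\beta\|\rho\|_{1-\beta}$ and tends to zero as $n\to\infty$. In the first term the functions converge in $H^r$, or are $a$ times a function converging in $H^r$, and they are dominated by means of \eqref{e.n1}. Stop when $\int\|\rho\|_{1-\beta}^2dt$ reaches $K$, take expectations, and let $n\to\infty$. Then let $K\to\infty$, using that $u$ is bounded. This gives
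\[
\E\langle G(m_T),\rho_T\rangle-\E\langle u_0,m_0\rangle=\E\int_0^T\big\langle H(\cdot,\nabla u)-F(m)+a\cdot\nabla u,\rho\big\rangle\,dt,
\]
which is \eqref{e.verif}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.game}]
Given an admissible flow $m$, Proposition \ref{p.exist} with $\lambda=0$ provides a regular solution $(u,v)$ of \eqref{e.HJ}. By \eqref{e.Leg} and the differentiability of $H$, the function integrated in \eqref{e.verif} is nonnegative and vanishes exactly where $a=b(u)$.

The feedback $b(u)$ is part of a strategy. Indeed, change the measure as in Lemma \ref{l.gir}, solve \eqref{e.free} driven by $W'$ using Proposition \ref{p.forward}, and apply \eqref{e.absorb}. So the minimizers of $J(\,\cdot\,;m)$ are exactly the strategies with $a=b(u)$ almost everywhere for $\rho_t(dx)\,dt\,d\Pb$.

It follows that a strategy $(a,m)$ is an equilibrium if and only if $a=b(u)$ almost everywhere for $m_t(dx)\,dt\,d\Pb$. In that case $(m,u,v)$ solves \eqref{e.FP}--\eqref{e.HJ}. Conversely, a solution of the system gives the equilibrium $(b(u),m)$. Theorem \ref{t.wp} concludes the proof.
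\end{proof}

\appendix
\section{Corrector and product estimates}

The first lemma is a version, for our noise and range of indices, of the anomalous regularization estimates in \cite{CM,GGM,LT}.

\begin{lemma}\label{l.corr}
Let $1<l<1+\frac d2-\alpha$. There are $c,C>0$, depending on $d,\alpha,l$, such that for $\rho\in H^{1-l}$,
\begin{equation}\label{e.corr}
\eps^2\sum_j\|\dv(\sigma_j\rho)\|_{-l}^2-2\kappa\|\nabla\rho\|_{-l}^2\le\eps^2\big(-c\|\rho\|_{\gamma-l}^2+C\|\rho\|_{-l}^2\big).
\end{equation}
For $l=1$ this holds with $c=0$. In both cases
\begin{equation}\label{e.cross}
\sum_j\|\dv(\sigma_j\rho)\|_{-l}^2\le C\|\rho\|_{1-l}^2,\qquad\Big\|\sum_j\sigma_j\cdot\nabla v_j\Big\|_{l-1}\le C\|v\|_l .
\end{equation}
\end{lemma}
\begin{proof}
For any vector field $f$ we have $\sum_j|\langle\sigma_j,f\rangle|^2=\|f\|_{-r}^2$. Hence
\[
\sum_j|(\dv(\sigma_j\rho))^\wedge(\eta)|^2=|\eta|^2\sum_\xi\jb{\xi-\eta}^{-2r}|\hat\rho(\xi)|^2 .
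\]
So the left side of \eqref{e.corr} equals $\eps^2\sum_\xi S(\xi)|\hat\rho(\xi)|^2$, where
\[
S(\xi)=\sum_k\jb k^{-2r}\big(w(\xi+k)-w(\xi)\big),\qquad w(\eta)=|\eta|^2\jb\eta^{-2l}.
\]
If $l=1$, then $w=1-\jb\cdot^{-2}$, so $S(\xi)\le C\jb\xi^{-2}$.

Let $l>1$. Put $a=2l-2\in(0,d-2\alpha)$, $n=|\xi|$, $e=\xi/n$ and $w_n(y)=|y|^2(n^{-2}+|y|^2)^{-l}$. Then
\[
n^{2l-2\gamma}S(\xi)=n^{-d}\sum_{y\in n^{-1}\Z^d}\frac{w_n(y)-w_n(e)}{(n^{-2}+|y-e|^2)^r}.
\]
The regions $|y|<\delta$, $|y-e|<\delta$ and $|y|>1/\delta$ contribute $O(\delta^{d-a}+\delta^{1-2\alpha}+\delta^{2\alpha})$, uniformly for $n\ge1/\delta$. On the remaining region the sum is a Riemann sum. So, as $n\to\infty$ and uniformly in $e$, it converges to
\[
\int_{\R^d}\frac{|y|^{-a}-1}{|y-e|^{d+2\alpha}}\,dy=\int_{|y|<1}\frac{(|y|^{-a}-1)(1-|y|^{a+2\alpha-d})}{|y-e|^{d+2\alpha}}\,dy .
\]
The equality comes from the inversion $y\mapsto y/|y|^2$ on $\{|y|>1\}$. The last integral is negative and independent of $e$. Thus $S(\xi)\le-c\jb\xi^{2\gamma-2l}$ for all but finitely many $\xi$, which proves \eqref{e.corr}. The first bound in \eqref{e.cross} follows from \eqref{e.corr}, and the second is its dual.
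\end{proof}

\begin{lemma}\label{l.bil}
For $\rho\in H^{1-\beta}$, we have $\|\rho\nabla\Lambda^{-2\beta}\rho\|_{-r}\lesssim\|\rho\|_{-\beta}\|\rho\|_{\gamma-\beta}$.
\end{lemma}
\begin{proof}
Let $\psi(\eta)=\eta\jb\eta^{-2\beta}$ and $a(\xi)=\jb\xi^{-\beta}|\hat\rho(\xi)|$. The $k$-th Fourier coefficient of the product is
\[
\frac i2\sum_{\xi+\eta=k}(\psi(\xi)+\psi(\eta))\hat\rho(\xi)\hat\rho(\eta).
\]
By symmetry we may restrict the sum to $|\eta|\le|\xi|$.

If $|\eta|\le|\xi|/2$, then $\jb k$ and $\jb\xi$ are comparable, and $|\psi(\xi)+\psi(\eta)|\lesssim\jb\eta^{1-2\beta}$. Also $\sum_{|\eta|\le|k|}\jb\eta^{2-2\beta}\lesssim\jb k^{d+2-2\beta}$. By the Cauchy-Schwarz inequality, this part of the sum, multiplied by $\jb k^{-r}$, is bounded by a constant times
\[
\Big(\sum_{\xi+\eta=k}\jb\xi^{2\gamma}a(\xi)^2a(\eta)^2\Big)^{1/2}.
\]

If $|\eta|>|\xi|/2$, then $|\psi(\xi)+\psi(\eta)|\lesssim|k|\jb\xi^{-2\beta}$, since $\psi$ is odd. This part, multiplied by $\jb k^{-r}$, is bounded by a constant times
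\[
\jb k^{1-r}\|a\|_{\ell^2}\Big(\sum_{|\xi|\ge|k|/2}a(\xi)^2\Big)^{1/2}.
\]
Square both bounds and sum over $k$. For the second one, use $\sum_{|k|\le2|\xi|}\jb k^{2-2r}\lesssim\jb\xi^{2\gamma}$.
\end{proof}

\begin{lemma}\label{l.comp}
Assume (H), and let $w,w'\in H^r(\T^d;\R^d)$. If $d\in\{2,3\}$ and $1\le l\le r$, then
\begin{equation}\label{e.comp1}
\|H(\cdot,w)\|_l\lesssim(1+\|w\|_r)(1+\|w\|_l).
\end{equation}
For all $d\le3$, we have $\|D_pH(\cdot,w)\|_r\lesssim(1+\|w\|_r)^2$ and
\[
\|H(\cdot,w)-H(\cdot,w')\|_r+\|D_pH(\cdot,w)-D_pH(\cdot,w')\|_r\lesssim(1+\|w\|_r+\|w'\|_r)^2\|w-w'\|_r .
\]
\end{lemma}
\begin{proof}
Let $\Phi$ be one of $H$, $D_pH$, $D_p^2H$. First let $d\in\{2,3\}$. We have
\[
\nabla[\Phi(\cdot,w)]=D_x\Phi(\cdot,w)+D_p\Phi(\cdot,w)\nabla w .
\]
The $H^1$ norm of the first term is at most $C(1+\|w\|_1)$. Since $H^r\subset W^{1,d/\gamma}$, the norm of $D_p\Phi(\cdot,w)$ in $W^{1,d/\gamma}$ is at most $C(1+\|w\|_r)$. As $d/\gamma>d$, this space multiplies $L^2$ and $H^1$, and so by interpolation it multiplies $H^{l-1}$. This proves \eqref{e.comp1} for all three choices of $\Phi$.

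If $d=1$, then $r<1$. The functions $\Phi=D_pH$ and $\Phi=D_p^2H$ are bounded and Lipschitz, so the difference quotient form of the norm gives $\|\Phi(\cdot,w)\|_r\lesssim1+\|w\|_r$.

The bound on the differences follows from the fundamental theorem of calculus, because $H^r$ is an algebra.
\end{proof}

\end{document}
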